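# An Approximation Scheme for Multidimensional Consumer Utility

Claude

*Autonomous unpublished manuscript*

**Abstract.** When goods are rationed through waiting or paperwork, payments are wasted and the natural objective is the buyers' total utility. We study this objective for $n$ unit-demand buyers and $m$ items with independent values. Goldner, Lundy, and Tsilivis gave a polynomial-time $(5.67+\varepsilon)$-approximation to the optimal Bayesian incentive compatible (BIC) mechanism, and Cai, Li, and Wu obtained a factor of $3.80$. We give a $(1+\varepsilon)$-approximation in polynomial time for every fixed $\varepsilon>0$. The mechanism is exactly BIC and ex-post individually rational. Each buyer chooses from a menu of priced lotteries over a constant number of items, and contention resolution serves every choice at the same rate. The proof combines a polynomial-size upper bound on optimal utility with a theorem that small interim allocation probabilities are limited, up to a small loss, only by expected supply.

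## 1 Introduction

Many scarce goods are rationed by ordeal. A clinic lets a queue build up, or an agency makes its application tedious, and those who value the service most persist. This effort screens applicants as a price would, but nobody collects it. The designer's objective is then *consumer utility*: the value allocated minus the payments burned.

Hartline and Roughgarden [HR08] solved this problem for single-dimensional buyers. With heterogeneous items, the natural linear program has size exponential in the number of items. Goldner, Lundy, and Tsilivis [GLT26] gave the first constant-factor approximation for unit-demand buyers with independent values. Their factor is $5.67+\varepsilon$ in general and $3.164$ for i.i.d. values. Cai, Li, and Wu [CLW26] obtained $3.80$ for a class of submodular valuations that includes unit demand. We show that, in polynomial time, one can come arbitrarily close to the optimum.

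**Our Results.** There are arbitrarily many unit-demand buyers and items, and all values are independent with finite means.

- *An approximation scheme.* For every fixed $\varepsilon>0$, a randomized polynomial-time algorithm computes a BIC, ex-post individually rational mechanism with a $1-\varepsilon$ fraction of the optimal utility (Theorem 3).
- *Short requests suffice.* Each buyer requests a lottery over a number of items that depends only on $\varepsilon$. Some such dependence is necessary. Mechanisms in which each buyer requests one item, as in [GLT26], cannot beat the factor $e/(e-1)$ (Proposition 1).
- *A feasibility theorem.* Small probabilities can be added to any implementable interim allocation at almost no loss, provided that supply is respected in expectation (Theorem 1).

Our menus are less simple than those of [GLT26] and the auctions of [CLW26], and we treat only unit demand. The exponent of our running time is a tower-type function of $1/\varepsilon$. Whether a fully polynomial scheme exists remains open.

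**Our Approach: Short Lists.** Each buyer gets a threshold for each item, chosen so that only a constant number of her values are expected to clear their thresholds. The items that clear, with their values, form her *list*. We optimize over mechanisms that see only lists.

Unlisted values still affect incentives. However, if many items each have a small chance of reaching a given value, then raising one typical item to that value barely changes expected utility. This lets us treat unlisted values as known constants. The resulting relaxation is valid for *every* choice of thresholds. It can be rounded when the thresholds match its own allocation probabilities, and a projection argument finds such thresholds.

**Combining Buyers.** The relaxation may give a buyer unlisted items, which she need not actually value. We replace them by a lottery spread thinly over many items that she does value. Theorem 1 shows that these thin lotteries fit into the capacity left by the listed items. This avoids the $1-1/e$ loss of item-by-item contention resolution.

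**Related Work.** Logarithmic guarantees against the larger benchmark of welfare appear in [GL25, ESS25, Ezr26]. Cai, Daskalakis, and Weinberg [CDW12] optimize BIC mechanisms in time polynomial in the number of *types*, which is exponential here. We use their representation of interim allocations by virtual-welfare maximizers. For revenue from one unit-demand buyer, there is a quasi-polynomial scheme for optimal lotteries [KMSSW19] and a polynomial scheme for item pricing [BGPT25].

We handle unusually high utilities by a core–tail split [BILW14] and the deletion argument of [GLT26]. Lemma 1 is a version of replica–surrogate matching [HKM11, BH11, DW12]. Theorem 1 parallels the division into crucial and non-crucial edges in stochastic matching [BDH20, BD20], where Behnezhad [Beh26] also uses a bound on total covariance. Those papers assume independent edges, whereas all of a buyer's edges here depend on her type. The search for thresholds follows the round-or-cut method [CFLP00].

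## 2 Preliminaries

### 2.1 Buyers, menus, and burned payments

Buyer $i$ has value $V_{ij}\ge0$ for item $j$, and all values are independent. A mechanism allocates a matching and charges nonnegative payments. Let $\mathrm{OPT}$ be the supremum of expected total utility over BIC, interim individually rational mechanisms. Discard buyers whose values are always zero. With $\Sigma:=\sum_{i,j}\mathbb E V_{ij}$, we have $\Sigma/(nm)\le \mathrm{OPT}\le\Sigma$.

An *option* is an allocation vector with a price, and every menu contains the null option. A buyer's interim allocation and payment $(x(v),p(v))$ form a menu, so they extend to all $v\in\mathbb R_+^m$. Her utility $u(v)=v\cdot x(v)-p(v)$ is convex and nondecreasing, with subgradient $x(v)$.

Until Appendix A, the distributions have finite supports and are given explicitly. Write $V_{ij}=b_{ij}(\xi_{ij})$, where the $\xi_{ij}$ are independent and uniform on $(0,1)$ and $b_{ij}$ is nonincreasing. Set $b_{ij}(s)=0$ for $s\ge1$.

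We take $\varepsilon$ sufficiently small, with $1/\varepsilon$ an integer. The notation $O(\cdot)$ hides absolute constants. "Constant" and "polynomial" allow dependence on $\varepsilon$.

### 2.2 Implementable interim allocations

Suppose the buyers hold independent *labels* $t_i$ from finite sets. A rule $x_{ij}(t_i)$ is *implementable* if some random matching, depending on the labels, gives $j$ to $i$ with conditional probability $x_{ij}(t_i)$. Implementable rules form a compact, convex, downward-closed set. We use three facts.

- **(F1)** By separation, $x\ge0$ is implementable if and only if $\langle\phi,x\rangle\le\mathbb E\,\mathrm{MWM}(\phi)$ for all weights $\phi_{ij}(t_i)\ge0$. Here $\langle\phi,x\rangle:=\sum_i\mathbb E[\phi_i(t_i)\cdot x_i(t_i)]$, and $\mathrm{MWM}$ is the maximum weight of a matching.
- **(F2)** If $x\ge0$ is coordinatewise within $\varepsilon/(nm)$ of an implementable rule, then $(1-\varepsilon)x$ is implementable. Indeed, with probability $\varepsilon$ we may allocate a uniformly random edge instead.
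- **(F3)** Let $c\le 1$. If $x$ is implementable and every label with a nonzero allocation becomes at most $1/c$ times as likely, then $cx$ is implementable. Each such label is submitted with probability $c$. Otherwise the buyer submits a dummy that restores the old distribution, and her edge is discarded.

### 2.3 Surcharges

Approximate incentive constraints can be repaired by raising prices. Consider a random type $t$ with utility $w(t,o)$ for each option in a finite menu. Fix a *reference choice* $o$, jointly distributed with $t$, with law $\mu$. Its *regret* is $r:=\max_{o'}w(t,o')-w(t,o)$.

**Lemma 1.** *Add surcharges $c\ge0$ to the non-null options, and let $o'$ be a best choice afterwards. Suppose each option with a positive surcharge is chosen with at least $1+\varepsilon$ times its reference probability. Then, for every $\tau\in[0,\infty]$,*
$$\mathbb E\min\{w(t,o')-c_{o'},\tau\}\ \ge\ \mathbb E\min\{w(t,o),\tau\}-\tfrac1\varepsilon\,\mathbb E\min\{r,\tau\}.$$
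*With finitely many types, there are such surcharges and choices for which no non-null option exceeds $1+\varepsilon$ times its reference probability.*

*Proof.* Optimality of $o'$ gives $c_{o'}\le c_o+r$. Hence
$$(1+\varepsilon)\,\mathbb E\min\{c_o,\tau\}\le\mathbb E\min\{c_{o'},\tau\}\le\mathbb E\min\{c_o,\tau\}+\mathbb E\min\{r,\tau\}.$$
The buyer can still take $o$ or the null option, so her truncated utility falls by at most $\min\{c_o,\tau\}$. This proves the inequality. For existence, solve the transportation problem that assigns types to options with capacities $(1+\varepsilon)\mu$, leaving the null option uncapacitated. Use the dual variables of the capacities as surcharges. ∎

## 3 Small probabilities need only expected supply

**Theorem 1.** *There is a computable $\delta=\delta(\varepsilon)\in(0,1)$ with the following property. Let $z$ be implementable, let $0\le y_{ij}(t_i)\le\delta$, and put $x=z+y$. Suppose $\sum_jx_{ij}(t_i)\le1$ for all $i,t_i$ and $\sum_i\mathbb E x_{ij}(t_i)\le1$ for all $j$. Then $(1-\varepsilon)x$ is implementable.*

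The proof uses regularized dual prices for the matching problem. These prices react only mildly to each buyer, so the prices of most buyer–item pairs are nearly independent. For such pairs, even a low quantile of each price covers the edge between them.

*Proof.* Fix a small $\alpha$ with $1/\alpha$ an integer. By (F1), it suffices to show $\langle\phi,x\rangle\le(1+O(\alpha))\,\mathbb E\,\mathrm{MWM}(\phi)$.

**Bounding the weights.** We separate scales as in [GP13]. Group the positive weights into classes $[\alpha^{-r},\alpha^{-r-1})$. Delete the residue of $r$ modulo $1/\alpha$ that contributes least to $\langle\phi,x\rangle$, losing at most an $\alpha$ fraction. The remaining classes form blocks, each with weight ratio at most $W:=\alpha^{-1/\alpha}$, and successive blocks are separated by a factor $1/\alpha$.

Merge the blocks' optimal matchings greedily, heaviest first. A retained edge excludes at most two edges from each lighter block, and their total weight is at most $4\alpha$ times its own. So the blocks' optima sum to at most $(1+4\alpha)\mathrm{MWM}$. We may therefore assume that all positive weights lie in $[1,W]$. Put $\nu:=\mathbb E\,\mathrm{MWM}$.

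**Stable prices.** Let $\lambda=\alpha/W$. For each label profile, choose vertex prices $p\ge0$ minimizing $\sum_v(p_v+\lambda p_v^2/2)$ subject to $p_i+p_j\ge\phi_{ij}$. Then $p_v\le W$, and comparison with an ordinary optimal dual gives $\sum_vp_v\le(1+\alpha)\mathrm{MWM}$.

The optimality conditions give multipliers $X_{ij}\ge0$ on tight edges of positive weight. Their vertex loads satisfy $L_v\le1+\lambda p_v\le2$, and $L_v=1+\lambda p_v$ when $p_v>0$. Since $X/2$ is a fractional matching, $\sum_iL_i\le2\,\mathrm{MWM}$.

Resample buyer $k$'s label, and mark the new quantities with primes. Let $I=\{i\ne k:p_i>p_i'\}$ and $J=\{j:p_j<p_j'\}$. By tightness, $X$ joins $I$ only to $J$, and $X'$ joins $J$ only to $I\cup\{k\}$. Thus $L(I)\le L(J)$ and $L'(J)\le L'(I)+L'_k$, which gives
$$\lambda\sum_{v\in I\cup J}|p_v-p_v'|\le L(I)-L'(I)+L'(J)-L(J)\le L_k'.$$
Adding the symmetric bound, $D_k:=\sum_{v\ne k}|p_v-p'_v|$ satisfies $D_k\le(L_k+L_k')/\lambda$. Therefore
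$$D_k\le4/\lambda,\qquad\sum_k\mathbb E D_k\le4\nu/\lambda.\tag{1}$$

**Few edges exceed the low quantiles.** Let $\bar p_j$ be an $\alpha$-quantile of $p_j$, so that $\Pr(p_j<\bar p_j)\le\alpha\le\Pr(p_j\le\bar p_j)$. Define $\bar p_i(t_i)$ in the same way, conditional on $t_i$. Call $(i,j)$ *bad* for $t_i$ if $\phi_{ij}(t_i)\ge\bar p_i(t_i)+\bar p_j+2\alpha$.

Let $f_v$ equal $1$ when $p_v\le\bar p_v$, equal $0$ when $p_v\ge\bar p_v+\alpha$, and be linear in between. For a bad pair, $f_if_j=0$ always, while $\mathbb E[f_i\mid t_i]\,\mathbb E f_j\ge\alpha^2$. Hence
$$\alpha^2\,\mathbf 1\{(i,j)\text{ is bad}\}\le\bigl|\mathbb E[f_j\mid t_i]-\mathbb E f_j\bigr|+\bigl|\mathrm{Cov}(f_i,f_j\mid t_i)\bigr|.$$
By (1), the first terms have expected sum at most $4\nu/(\lambda\alpha)$.

For the second terms, fix $t_i$ and reveal the other labels in order, with martingale differences $d_k$. The covariance is $\sum_{k\ne i}\mathbb E[d_kf_i\,d_kf_j\mid t_i]$. We have $\sum_j|d_kf_j|\le4/(\lambda\alpha)$ pointwise. Also $\mathbb E|d_kf_i|\le\mathbb E|p_i-p_i'|/\alpha$, where the prime resamples $k$. By (1), the second terms have expected sum at most $16\nu/(\lambda\alpha)^2$.

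So the expected number of bad pairs is at most $20\nu/(\lambda^2\alpha^4)$. With $\delta=\alpha^7/(20W^3)$, they contribute at most $\alpha\nu$ to $\langle\phi,y\rangle$.

**Charging to vertices.** Every other pair satisfies $(1-2\alpha)\phi_{ij}\le\bar p_i+\bar p_j$. The matching that implements $z$ gives
$$\langle\phi,z\rangle\le\mathbb E\sum_v\Bigl[(p_v-\bar p_v)^++\bar p_v\mathbf 1\{v\text{ is matched}\}\Bigr].$$
Adding the two parts and using the constraints on $x$,
$$(1-2\alpha)\langle\phi,x\rangle\le\alpha\nu+\mathbb E\sum_v\max\{p_v,\bar p_v\}\le\alpha\nu+\frac{1+\alpha}{1-\alpha}\,\nu.$$
The last step uses $\mathbb E(\bar p_v-p_v)^+\le\alpha\,\mathbb E\bar p_v$ and $(1-\alpha)\mathbb E\bar p_v\le\mathbb E p_v$. ∎

## 4 A short-list upper bound on optimal utility

### 4.1 Choosing the lists

Call a positive matrix $q$ of ex-ante caps *admissible* if its row and column sums are at most $2$. Welfare can be much larger than utility, so we first find a scale $\theta_i$ for each buyer against which errors can be measured.

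**Lemma 2.** *For admissible $q$, one can compute $\pi_{ij}\ge q_{ij}$ and $\theta_i>0$ with $\sum_j\pi_{ij}\le4$, $\sum_i\theta_i\le32\,\mathrm{OPT}$, and*
$$\mathbb E\max_j\frac{q_{ij}V_{ij}}{\pi_{ij}}\le\theta_i,\qquad q_{ij}\,b_{ij}(\pi_{ij})\le\theta_i\pi_{ij}.$$
*The time is polynomial in the input size and $1/\min q_{ij}$.*

*Proof.* Suppress $i$. For $c$ in the probability simplex, put $\rho=q+c$, $\ell_j=q_j/\rho_j$, and $\Theta(c)=\mathbb E\max_j\ell_jV_j$. As in a pseudo-market [HZ79], Kakutani's theorem gives a $c$ that is itself the distribution of a maximizer of $\ell_jV_j$, under suitable tie-breaking.

At this $c$, let the buyer choose an item $j$ and request it for free with probability $\ell_j/2$. She requests $j$ with probability $c_j\ell_j/2\le q_j/2$, so each item expects at most one request. Independent requests of this kind can each be served with probability exactly $1-1/e$ [FV06; GLT26, Section 5.2]. The result is BIC, so $\sum_i\min\Theta_i\le4\,\mathrm{OPT}$.

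The function $\Theta$ is convex and can be evaluated exactly, so the ellipsoid method finds a $c$ within a factor $2$ of the minimum. For this $c$, put $\theta=4\Theta(c)$ and $w_j=\ell_jb_j(\rho_j)$. Since $\sum_j\rho_j\le3$,
$$\Pr\Bigl(\max_j\ell_jV_j>t\Bigr)\ge1-\exp\Bigl(-\sum_{j:w_j>t}\rho_j\Bigr)\ge\frac14\sum_{j:w_j>t}\rho_j.$$
Integrating over $t\ge0$ gives $\sum_jq_jb_j(\rho_j)\le\theta$. Take $\pi_j=\rho_j+q_jb_j(\rho_j)/\theta$. ∎

Let $\delta$ be as in Theorem 1. For a parameter $K\ge1$, put
$$\zeta=\varepsilon^2/K,\qquad\eta=\delta\zeta^3.$$
The *candidates* for $K$ are the first $\varepsilon^{-2}$ terms of the sequence $K_1=1$, $K_{r+1}=1/\eta(K_r)$. For $R\ge1$, put $k=\lceil4R/\zeta\rceil$. Let $\Gamma=\Gamma(R)$ be an integer, depending only on $\varepsilon,K,R$, that is large enough for (10) and (12) below. Set $R_1=1$ and $R_{r+1}=R_r+\Gamma(R_r)$.

Fix $K$, an admissible $q$, and a buyer, whose index we suppress. By Lemma 2, $\sum_jq_jb_j(\pi_j)\le4\theta$. Telescoping gives an $R=R_r$ with $r\le\lceil4/\zeta\rceil$ such that
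$$\sum_jq_j(\overline b_j-\underline b_j)\le\zeta\theta,\quad\text{where }\ \overline b_j:=b_j(R\pi_j),\ \ \underline b_j:=b_j((R+\Gamma)\pi_j).\tag{2}$$

Let $S=\{j:\xi_j\le R\pi_j\}$. The buyer's *list* is $h=(S,V_S)$ if $|S|\le k$, and $h=\bot$ otherwise. By Markov's inequality, $\Pr(h=\bot)\le\zeta$. There are polynomially many lists.

Note that $V_j\ge\overline b_j$ on $S$ and $V_j\le\overline b_j$ off $S$. For $h\ne\bot$, let $\hat v(h)$ agree with $V$ on $S$ and with $\underline b$ elsewhere.

### 4.2 The relaxation

Each buyer has a bound $\tau\ge0$, ex-ante allocations $\tilde q_j$, and two further groups of variables.

*Core.* Each list $h\ne\bot$ has an allocation $z(h)\ge0$ supported on $S$, an additional allocation $y(h)\ge0$, and a constant $s(h)$. The constant represents the value of $y(h)$ minus the price. Put
$$w(h,h'):=z(h')\cdot\hat v(h)+s(h').$$
For $\bot$, all these quantities are zero.

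*Tail.* Each item has a nondecreasing rule $a_j$ from the support $v^1<v^2<\cdots$ of $V_j$ to $[0,1]$. With $v^0=0$, its utility is
$$d_j(v^l):=\sum_{r\le l}(v^r-v^{r-1})\,a_j(v^r).$$
This is the utility of a mixture of posted prices $v^{r-1}$, so the rule is truthful with nonnegative payments.

For a target $T$, let $\mathcal P(q)$ be the polynomial-size polytope defined by
$$w(h,h)\ge\max\{0,w(h,h')\},\tag{3}$$
$$s(h)\le\min\{\tau,\ y(h)\cdot\overline b\},\qquad\|z(h)+y(h)\|_1\le1,\tag{4}$$
$$\mathbb E[z_j(h)+y_j(h)+a_j(V_j)]\le\tilde q_j,\qquad\textstyle\sum_j\mathbb E\,a_j(V_j)\le\eta,\tag{5}$$
$$\tilde q\text{ has row and column sums at most }1,\qquad\textstyle\sum_i\tau_i\le70KT,\tag{6}$$
$$\textstyle\sum_i\mathbb E\bigl[\min\{w_i(h_i,h_i),\tau_i\}+\sum_jd_{ij}(V_{ij})\bigr]\ge T.\tag{7}$$

Ex-post feasibility is imposed only on $(z,a)$. Give each buyer the label $(h,V')$, where $V'$ is an independent copy of her values. Consider random matchings whose edges are colored *core* or *tail*. Let $\mathcal F$ be the set of $(z,a)$ for which some such matching satisfies
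$$z_j(h)=\Pr(\text{core edge to }j\mid h)\ \ (j\in S),\qquad a_j(v)=\Pr(\text{tail edge to }j\mid V_j'=v)$$
for every buyer. This set is convex and downward closed.

Let $q^*$ be the ex-ante allocation matrix of an optimal mechanism. The next theorem requires no relation between $q$ and $q^*$.

**Theorem 2.** *There are an absolute constant $C$ and a candidate $K$ such that the following holds. For every admissible $q$ and every $T\in[\mathrm{OPT}/2,\,(1-C\varepsilon)\mathrm{OPT}]$, some point of $\mathcal P(q)$ has $\tilde q=q^*$ and $(z,a)\in\mathcal F$.*

*Proof.* Let $(x,p,u)$ denote a buyer's interim rules in the optimal mechanism. Apply Lemma 2 to $q^\circ_{ij}=q^*_{ij}+1/(n+m)$, obtaining $\pi^\circ$ and $\theta^\circ$. Put $\ell_j=q_j^\circ/\pi_j^\circ$ and $\vartheta=\theta^\circ+\mathbb E u$. Then
$$\textstyle\sum_i\vartheta_i\le33\,\mathrm{OPT},\qquad\mathbb E\max_j\ell_jV_j\le\vartheta,\qquad\mathbb E\sum_jx_j(V)/\ell_j\le4.$$

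**Separating the core from the tail.** Pointwise, $\sum_r\min\{u,K_{r+1}\vartheta\}\mathbf 1\{u>K_r\vartheta\}\le3u$. So for some candidate $K$, the thresholds $\tau=K\vartheta$ and $\tau'=\vartheta/\eta$ satisfy
$$\textstyle\sum_i\mathbb E[\min\{u,\tau'\}\mathbf 1\{u>\tau\}]\le3\varepsilon^2\,\mathrm{OPT}.$$
These $\tau_i$ and $\tilde q=q^*$ satisfy (6).

Put $M=1/\zeta$. Let $G$ consist of the types $v$ in the support with
$$\textstyle u(v)\le\tau,\qquad\sum_jx_j(v)/\ell_j\le M,\qquad\max_j\ell_jv_j\le M\vartheta.$$
The last two conditions fail with total probability at most $5\zeta$, and $\zeta\tau=\varepsilon^2\vartheta$. With $g:=(u-\tau')^+$, we get
$$u=u\mathbf 1_G+\min\{u,\tau'\}\mathbf 1_{G^c}+g,\qquad\textstyle\sum_i\mathbb E[\min\{u,\tau'\}\mathbf 1_{G^c}]=O(\varepsilon^2)\mathrm{OPT}.\tag{8}$$

**The tail.** The function $g$ is convex and nondecreasing, with subgradient $x\mathbf 1\{u>\tau'\}$. Hence $a_j(v):=\mathbb E[x_j\mathbf 1\{u>\tau'\}\mid V_j=v]$ is nondecreasing. Also $\sum_j\mathbb E a_j\le\Pr(u>\tau')\le\eta$.

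Following [GLT26], take an independent copy $V'$ and turn it into $V$ one coordinate at a time. Each step raises $g$ by at most the loss from then setting that coordinate to zero. Therefore
$$(1-\eta)\,\mathbb E g\le\mathbb E\bigl(g(V)-g(V')\bigr)^+\le\sum_j\mathbb E[g(V)-g(V_{-j},0)]\le\sum_j\mathbb E\,d_j(V_j).\tag{9}$$
The last step applies the subgradient inequality between consecutive support points.

**Most lists are stable.** Write $\tilde v_j=\min\{v_j,M\vartheta/\ell_j\}$ and define
$$f(v):=\max\Bigl\{0,\ \max_{v'\in G}\bigl[x(v')\cdot\tilde v-p(v')\bigr]\Bigr\}.$$
This function is nondecreasing, equals $u$ on $G$, and is at most $\min\{u,M^2\vartheta\}\le\min\{u,\tau'\}$. It is $M$-Lipschitz in $\tilde v$ for the norm $\max_j\ell_j|\tilde v_j|$.

Let the $L_j$ be independent, each distributed as $V_j$ given $j\notin S$, with $L_j=0$ if $R\pi_j\ge1$. For a set $I$ of items, put $f_I(v_I)=\mathbb E f(v_I,L_{-I})$. Thus $f_S(V_S)=\mathbb E[f\mid h]$.

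Let $\lambda=\zeta/k$. For $|I|<k$ and $j\notin I$, call $(I,j)$ *sensitive* if
$$f_{I\cup\{j\}}(v_I,\underline b_j)>f_I(v_I)+3\lambda\vartheta\quad\text{for some }v_I\ge0.$$
By the Lipschitz bound, the difference then exceeds $\lambda\vartheta$ at a point of a fixed grid with at most $(M^2/\lambda+1)^k$ points.

Fix $I$ and a grid point $v_I$, and put $\psi_j(l)=f_{I\cup\{j\}}(v_I,l)-f_I(v_I)$. The variables $\psi_j(L_j)$ are orthogonal components of $f(v_I,L_{-I})$, so $\sum_j\mathbb E\psi_j(L_j)^2\le M^4\vartheta^2$. Each $\psi_j$ is nondecreasing with $\psi_j(0)\le0$. If $\psi_j(\underline b_j)>\lambda\vartheta$, then $\underline b_j>0$, so $(R+\Gamma)\pi_j<1$ and $\Pr(L_j\ge\underline b_j)\ge\Gamma\pi_j$. The weights $\pi_j$ of these items therefore sum to at most $M^4/(\lambda^2\Gamma)$.

Since $\sum_I\Pr(I\subseteq S)\le e^{4R}$, the probability that $S$ contains $I\cup\{j\}$ for some sensitive pair is at most
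$$Re^{4R}\,(M^2/\lambda+1)^k\,\frac{M^4}{\lambda^2\Gamma}\ \le\ \zeta.\tag{10}$$
Call a list *stable* if it is not $\bot$ and contains no sensitive pair. A list is stable with probability at least $1-2\zeta$.

**A menu with small regret.** For each stable $h'=(S',v'_{S'})$, let $z^0(h')$ and $y^0(h')$ be the restrictions of $\mathbb E[x\mathbf 1_G\mid h']$ to $S'$ and to its complement. Put
$$s^0(h')=\mathbb E[u\mathbf 1_G\mid h']-z^0(h')\cdot\hat v(h'),\qquad w^0(h,h')=z^0(h')\cdot\hat v(h)+s^0(h').$$
Then $s^0(h')\le y^0(h')\cdot\overline b$, and $w^0(h',h')=\mathbb E[f\mathbf 1_G\mid h']\le\tau$.

Suppose $h=(S,v_S)$ has $\ell_jv_j\le M\vartheta$ for all $j\in S$. Then
$$\begin{aligned}w^0(h,h')&=\mathbb E\bigl[\mathbf 1_G(V)\bigl(x(V)\cdot(\hat v(h)_{S'},V_{-S'})-p(V)\bigr)\,\big|\,h'\bigr]\\&\le f_{S'}(\hat v(h)_{S'})\\&\le f_{S\cap S'}(v_{S\cap S'})+3\zeta\vartheta\\&\le f_S(v_S)+3\zeta\vartheta.\end{aligned}$$
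The first inequality holds because, on $G$, no coordinate of $(\hat v(h)_{S'},V_{-S'})$ is truncated. The second removes the items of $S'\setminus S$ one at a time, using stability of $h'$. The third uses monotonicity and $L_j\le v_j$ for $j\in S$.

Let each stable list choose its own option, and let the other lists choose the null option. Outside an event of probability $3\zeta$, the regret is at most $\mathbb E[f\mathbf 1_{G^c}\mid h]+3\zeta\vartheta$. By (8), the expected regrets, truncated at $\tau_i$, sum to $O(\varepsilon^2)\mathrm{OPT}$.

Lemma 1 now gives surcharges $c$ and best choices, with $\bot$ taking the null option. Each option $h'$ is chosen with probability at most $(1+\varepsilon)\Pr(h=h')$. The total truncated utility is at least $\sum_i\mathbb E[u\mathbf 1_G]-O(\varepsilon)\mathrm{OPT}$.

**A point of the relaxation.** When $h=(S,v_S)$ chooses $h'$, give it
$$z=z^0(h')|_S,\qquad y=y^0(h')+z^0(h')|_{S^c},\qquad s=s^0(h')-c_{h'}+z^0(h')|_{S^c}\cdot\underline b.$$
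This leaves the option's value to $h$ unchanged. It does not raise the value to any other list, because $\hat v\ge\underline b$. Moreover, $s\le y\cdot\overline b$ and $s\le w^0(h',h')\le\tau$.

Average over the choice of $h$, and multiply $(z,y,s)$ by $1-2\varepsilon$. Constraints (3) and (4) hold. Constraint (5) holds because $\mathbb E[z_j+y_j]\le\mathbb E[x_j\mathbf 1_G]$ and $G$ is disjoint from $\{u>\tau'\}$. Constraint (7) follows from (8) and (9).

To see that $(z,a)\in\mathcal F$, let a buyer with label $(h,V')$ submit a type to the optimal mechanism as follows.

1. If $u(V')>\tau'$, she submits $V'$, and her edge is colored tail.
2. Otherwise, with probability $(1-2\varepsilon)/\Pr(u\le\tau')$, she draws her choice $h'$. If it is not null, she draws a type from the prior conditioned on $h'$. If that type lies in $G$, she submits it, and her edge is colored core.
3. In all other cases she submits a dummy, and her edge is discarded.

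Steps 1 and 2 submit each type with at most its prior probability. The dummies can therefore be drawn so that the submitted type follows the prior. The tail probabilities then equal $a$, and the core probabilities are at least $z$. ∎

## 5 From the relaxation to a mechanism

**Lemma 3.** *Let $T\ge\Sigma/(2nm)$. Suppose a point of $\mathcal P(q)$ has $\tilde q\le q$, and its $(z,a)$ is coordinatewise within $\varepsilon/(2nm)$ of $\mathcal F$. Then, in randomized polynomial time, one can compute a BIC, ex-post individually rational mechanism with utility at least $T-O(\varepsilon)(T+\mathrm{OPT})$.*

We first build a menu for each buyer and then combine the buyers.

### 5.1 The single-buyer menus

Put $\Lambda=\theta+\tau$. Then
$$\textstyle\sum_i\Lambda_i\le32\,\mathrm{OPT}+70KT.\tag{11}$$
By (4), we may scale down each $y(h)$ so that $y(h)\cdot\overline b=s(h)^+\le\Lambda$. Write $\bar y_j=\mathbb E y_j(h)$.

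**Replacing the unlisted items.** Partition the items with $\underline b_j\ge\zeta\Lambda$ into $N=N(\zeta)$ classes. The last class has $\underline b_j\ge\Lambda/\zeta$. Within each other class, the numbers $\underline b_j$ differ by a factor of at most $1+\zeta$.

For a class $c$, put $s_c(h)=\sum_{j\in c}y_j(h)\underline b_j$ and $\sigma_c=\mathbb E s_c(h)$. Discard the classes with $\sigma_c<\zeta\Lambda/N$. We require
$$\beta:=\frac N{\zeta\Gamma}\le\min\Bigl\{\delta,\ \frac\zeta k,\ \frac{\zeta^3}N\Bigr\}.\tag{12}$$

Draw a set $B$ that contains each item of the remaining classes independently with probability $\Gamma\pi_j<1$. We can make $B$ independent of $h$ while ensuring that $V_j\ge\underline b_j$ on $B$. For $j\in S$, toss a coin. For $j\notin S$, include $j$ when $\xi_j\le R\pi_j+\Gamma\pi_j(1-R\pi_j)$. For $j$ in a remaining class $c$, define
$$y'_j(h,B):=\frac{s_c(h)}{\sigma_c}\cdot\frac{\bar y_j}{\Gamma\pi_j}\,\mathbf 1\{j\in B\},$$
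and set all other coordinates to zero.

The value of $y'$ in class $c$, measured by $\underline b$, is $s_c(h)Z_c$, where
$$Z_c=\sum_{j\in c\cap B}\frac{\bar y_j\underline b_j}{\sigma_c\Gamma\pi_j}.$$
This variable has mean $1$. By Lemma 2, each summand is at most $\beta$, so its variance is at most $\beta$.

If $|B|>4\Gamma/\zeta$ or some $|Z_c-1|>\zeta$, replace $B$ by the empty set. By Markov's and Chebyshev's inequalities, this happens with probability at most $2\zeta$. Afterwards,
$$y'_j\le\beta q_j/\pi_j\le\delta,\qquad\mathbb E y'_j\le\bar y_j,\qquad\|z(h)+y'(h,B)\|_1\le1+5\zeta.\tag{13}$$
For the last bound, the last class has mass at most $2\zeta$, and the mass of each other class grows by a factor of at most $(1+\zeta)^2$. The final scaling will remove this small excess.

**The core menu.** For each $(h,B)$ with $h\ne\bot$, offer the vector $z(h)+y'(h,B)$ at price
$$\bigl(y'\cdot\underline b-s(h)\bigr)^++(z+y')\cdot(\overline b-\underline b).$$
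There are polynomially many options, each supported on at most $k+4\Gamma/\zeta$ items. The reference choice is the buyer's own $(h,B)$, or the null option if $h=\bot$. Its law $\mu$ can be computed exactly.

The reference choice gives utility at least $w(h,h)-e$, where
$$e=\bigl(s(h)-y'\cdot\underline b\bigr)^++(z+y')\cdot(\overline b-\underline b).$$
We have $\mathbb E e=O(\zeta\Lambda)$. Indeed, (2) bounds the expectations of $y\cdot(\overline b-\underline b)$ and $(z+y')\cdot(\overline b-\underline b)$. The remaining shortfall has four sources: items in no class, discarded classes, the deviations $|Z_c-1|\le\zeta$, and emptying $B$. Each costs $O(\zeta\Lambda)$ in expectation.

Now let a buyer with list $h\ne\bot$ choose any option $(h',B')$. Her values off $S$ are at most $\overline b$, so her utility is at most
$$w(h,h')+\sum_{j\in S}y'_j(h',B')V_j\ \le\ w(h,h)+k\beta\max_j\frac{q_jV_j}{\pi_j}.$$
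By Lemma 2, (12), and $\Pr(h=\bot)\le\zeta$, the regret $r$ satisfies
$$\mathbb E\min\{r,\tau\}=O(\zeta\Lambda).\tag{14}$$

**The tail menu.** For each item $j$, draw an independent $\omega_j$ uniformly from $(0,\delta)$. Offer the single-item menu of the nondecreasing rule
$$v\mapsto\max\{a_j(v),\delta\}\,\mathbf 1\{a_j(v)>\omega_j\},$$
priced as in Section 4.2. This rule has mean $a_j$, so its utility $Y_j$ satisfies $\mathbb E Y_j=\mathbb E d_j(V_j)$.

Call $j$ *active* if $a_j(V_j)>\omega_j$. Inactive items have $Y_j=0$. By (5), the expected number of active items is at most $\eta/\delta=\zeta^3$.

### 5.2 Combining the buyers

**The reference allocation is nearly implementable.** Consider the following law $\bar\mu$ on labels.

- A core label $(h,B)$ has probability $(1-\varepsilon)\mu(h,B)$ and allocation $z+y'$.
- A tail label $(j,v)$ has probability $\Pr(V_j=v)\min\{1,a_j(v)/\delta\}$ and receives item $j$ with probability $\max\{a_j(v),\delta\}$.
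- A null label takes the remaining probability.

Call this rule $x$. Let $x^{\rm big}$ consist of the vectors $z$ and the tail allocations with $a_j(v)>\delta$. All entries of $x-x^{\rm big}$ are at most $\delta$.

Mixing in a uniformly random colored edge, as in (F2), shows that $(1-\varepsilon)(z,a)\in\mathcal F$. Start from a colored matching that witnesses this, and change the buyers' labels one at a time.

With new label $(h,B)$, buyer $i$ draws $V'$, runs the old rule, and keeps only a core edge to an item of $S$. With new label $(j,v)$, where $a_j(v)>\delta$, she draws an old label conditioned on $V'_j=v$ and keeps only a tail edge to $j$. Otherwise she gets nothing.

For any fixed labels of the other buyers, her probability of receiving each item does not increase. We can therefore couple her new outcome with the old matching, averaged over her old label, so that whenever she now receives $j$, the old matching also gave her $j$. Use this coupled matching for everyone else. Their colored outcomes keep the same law, conditional on their labels.

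After all buyers are processed, we have implemented $(1-\varepsilon)x^{\rm big}$. By (5), (6), and (13), Theorem 1 applies to $(1-5\varepsilon)x$. Hence
$$(1-6\varepsilon)x\text{ is implementable under }\bar\mu.\tag{15}$$

**Controlling demand.** Let $N_0$ be the total number of labels. Let $\gamma'$ be a sufficiently small absolute constant times $\varepsilon/(nmN_0)$, and put $\Delta=\varepsilon^2T/n$.

Add independent noise, uniform on $[0,\Delta]$, to each core price. This raises regret by at most $\Delta$. Consider demand in the core menu alone. An option's demand is now $1/\Delta$-Lipschitz in its own surcharge and nondecreasing in the other surcharges.

Start with zero surcharges and repeatedly estimate all demands to within $\gamma'$ by sampling. While some estimate exceeds $(1+\varepsilon)\mu(o)+2\gamma'$, raise that option's surcharge by $\Delta\gamma'$. Every surcharged option keeps demand at least $(1+\varepsilon)\mu(o)$, so Lemma 1 applies. At termination, every demand is at most $(1+\varepsilon)\mu(o)+3\gamma'$.

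A surcharge is raised only when demand exceeds $\gamma'$. By Markov's inequality, it is then at most $2\Sigma/\gamma'$. So there are polynomially many steps.

The final menu is the union of the core and tail menus. Let $\hat u$ be the buyer's utility from the core menu alone. Separating the cases of no active item and exactly one active item,
$$\mathbb E\max\{\hat u,Y_1,\dots,Y_m\}\ge\mathbb E\min\{\hat u,\tau\}-\zeta^3\tau+(1-\zeta^3)\sum_j\mathbb E d_j(V_j).$$
By Lemma 1, (7), (11), and (14), these quantities sum over buyers to at least
$$T-O(\varepsilon)(T+\mathrm{OPT}).\tag{16}$$

**Computing a matching rule.** We use the Frank–Wolfe method in the following form [Jag13, Theorem 2]. Let $\Phi$ be a convex quadratic with polynomially bounded Hessian on a compact convex subset of a polynomial-dimensional unit cube. Suppose linear functions can be optimized over this set to any inverse-polynomial accuracy. Then, for any inverse-polynomial *gap* $g$, polynomial time suffices to find a convex combination $X$ of the optimizer's outputs with
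$$\nabla\Phi(X)\cdot(Y-X)\ge-g\quad\text{for every feasible }Y.$$

Over implementable rules, a linear function is maximized by a maximum-weight matching, after dividing each coefficient by its label's probability. The resulting interim probabilities can be estimated by sampling conditional on each label. The same holds over $\mathcal F$, where each edge takes its better color. We take these sampling errors to be negligible relative to the required accuracy.

Label each buyer by her choice from the final menu, and let $\mu'$ be the law of this label. By sampling, compute a positive distribution $\hat\mu$ within $2\gamma'$ of $\mu'$ in each coordinate. On non-null labels,
$$\hat\mu\le\bar\mu/(1-2\varepsilon)+5\gamma'.$$
Mark the probability above $\bar\mu/(1-2\varepsilon)$ as *excess*. Its total over all buyers is at most $5N_0\gamma'\le\varepsilon/(2nm)$.

Treating excess buyers as null, (15) and (F3) implement $(1-8\varepsilon)x$ for the others. Whenever some buyer is excess, instead serve only the first such buyer, according to $(1-8\varepsilon)x$. Each interim probability is then within $\varepsilon/(nm)$ of $(1-8\varepsilon)x$. By (F2), $(1-9\varepsilon)x$ is implementable under $\hat\mu$.

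Minimize the squared distance to $(1-9\varepsilon)x$ by Frank–Wolfe. This gives an explicit mixture of matching rules whose interim probabilities under $\mu'$ are within $O(N_0\gamma')$ of that target. With probability $\varepsilon$, allocate a uniformly random edge instead. The resulting interim probabilities $\chi$ satisfy
$$\chi_{ij}(o)\ge\kappa\,x_{ij}(o)+\frac{\varepsilon}{2nm},\qquad\kappa:=1-10\varepsilon.$$

**Exact incentives.** We can toss a coin of bias $\chi_{ij}(o)$ by simulating the other buyers. Given coins of biases $p_0$ and $p_1\ge p_0+g$, a Bernoulli factory tosses a coin of bias exactly $p_0/p_1$ using $O(g^{-2})$ tosses in expectation [NP05; BMMP24, Section 2]. As in [BMMP24], we use it to keep each matched edge with probability $\kappa x_{ij}(o)/\chi_{ij}(o)$.

The direct mechanism draws each buyer's menu and selects the best option $(x,p)$ for her report $v$. She receives item $j$ with interim probability exactly $\kappa x_j$, and she pays $v_jp/(v\cdot x)$ when she does. If $v\cdot x=0$, then $p=0$ and she pays nothing.

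Her expected payment is $\kappa p$. Every option's utility is thus multiplied by $\kappa$, and the mechanism is BIC. Since $0\le p\le v\cdot x$, payments are nonnegative and the mechanism is ex-post individually rational. Together with (16), this proves Lemma 3. ∎

## 6 The approximation scheme

### 6.1 Choosing the caps

Lemma 3 needs a solution whose allocations $\tilde q$ lie below the caps $q$ that defined the lists. Theorem 2 guarantees that each failed attempt moves us closer to $q^*$.

**Theorem 3.** *Fix $\varepsilon>0$. For unit-demand buyers with independent values, a randomized polynomial-time algorithm computes, with high probability, a mechanism with expected utility at least $(1-\varepsilon)\mathrm{OPT}$. The mechanism is BIC, ex-post individually rational, and matching-feasible. It has nonnegative payments and runs in expected polynomial time. Each buyer chooses from a menu of lotteries, each supported on a number of items bounded in terms of $\varepsilon$ alone.*

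*The distributions may have explicitly given finite supports. Alternatively, they may be arbitrary with finite means, given access to samples, distribution functions, and means.*

*Proof.* We treat finite supports here and general distributions in Appendix A. Put $\gamma=\varepsilon/(4nm)$. For each candidate $K$ and each target $T=(1+\varepsilon)^r\Sigma/(2nm)\le\Sigma$ with integer $r\ge0$, start from $q^0=0$. Repeat the following for at most $2n/\gamma^2+1$ rounds.

1. Set $q_{ij}=\gamma(\lceil q^0_{ij}/\gamma\rceil+1)$, which is admissible. Build $\mathcal P(q)$, and abandon $(K,T)$ if it is empty.
2. Run Frank–Wolfe with gap $\gamma^2/2$ on
$$\Phi=\|(z,a)-X'\|_2^2+\|\tilde q-q^0\|_2^2,$$
where $(z,a,\tilde q)$ comes from a point of $\mathcal P(q)$ and $X'\in\mathcal F$.
3. If $\Phi\le\gamma^2$, declare success. Otherwise replace $q^0$ by $\tilde q$.

On success, $\tilde q\le q$, and $(z,a)$ is within $2\gamma$ of $\mathcal F$ even after sampling error. So Lemma 3 applies.

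Suppose $K$ and $T$ are as in Theorem 2. In each round, that theorem supplies a feasible point with $\tilde q=q^*$ and $X'=(z,a)$. The gap inequality against this point gives
$$2(\tilde q-q^0)\cdot(q^*-\tilde q)\ge2\|(z,a)-X'\|_2^2-\gamma^2/2.$$
If the round fails, then
$$\|q^*-q^0\|_2^2-\|q^*-\tilde q\|_2^2\ge\Phi-\gamma^2/2>\gamma^2/2.$$
The squared distance starts at no more than $n$, so some round succeeds.

Apply Lemma 3 to the largest successful target, which is at least $(1-O(\varepsilon))\mathrm{OPT}$, and rescale $\varepsilon$. Since $q$ lies on a fixed grid, bit lengths stay polynomial. The algorithm makes polynomially many estimates, so its failure probability can be made exponentially small. ∎

### 6.2 Requests must contain several items

Say that a mechanism uses *$k$-item requests* if each buyer names at most $k$ items and can receive only a named item. Her request may depend on her own values and on coins independent of all values.

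**Proposition 1.** *For fixed $k$, mechanisms with $k$-item requests cannot guarantee more than a $1-e^{-k}$ fraction of $\mathrm{OPT}$, even for i.i.d. values.*

*Proof.* Take $n=m$, and let each value be $1$ with probability $n^{-1/2}$ and $0$ otherwise. Letting buyers pick free items in turn gives $\mathrm{OPT}\ge n-\sqrt n$.

Condition on the coins. Let $r_{ij}\le n^{-1/2}$ be the probability that $i$ names $j$ and $V_{ij}=1$. Then $\sum_{i,j}r_{ij}\le kn$. Item $j$ produces no value with probability at least
$$\prod_i(1-r_{ij})\ge\exp\Bigl(-\frac{\sum_ir_{ij}}{1-n^{-1/2}}\Bigr).$$
By Jensen's inequality, welfare, and hence utility, is at most $(1-e^{-k}+o(1))n$. ∎

### AI Disclosure

This paper was written by an AI system. Its proofs have not been refereed.

## Appendix A. General distributions

We round the values to a grid and sell very high values separately.

**Discretization.** Put $\gamma_0=\varepsilon^2/(nm)$ and $H_r=2^r\Sigma/\gamma_0$. Since $\sum_rH_r\mathbf 1\{V>H_r\}\le2V$, some $H=H_r$ with $0\le r\le2/\gamma_0$ satisfies
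$$H\sum_{i,j}\Pr(V_{ij}>H)\le\gamma_0\Sigma\le\varepsilon^2\,\mathrm{OPT},\qquad\sum_{i,j}\Pr(V_{ij}>H)\le\gamma_0.\tag{17}$$
Let $\bar V_{ij}=\min\{V_{ij},H\}$. Round it up to $\hat V_{ij}$ on the polynomial-size grid consisting of $H$ and the numbers $(1+\gamma_0)^l\gamma_0\Sigma/(nm)<H$ for integers $l\ge0$. The errors $e_i=\|\hat V_i-\bar V_i\|_1$ satisfy $\sum_i\mathbb E e_i\le2\varepsilon^2\,\mathrm{OPT}$.

Write $A_i=\{\max_jV_{ij}\le H\}$ and $\Upsilon=\sum_{i,j}\mathbb E(V_{ij}-H)^+$. Let $\widehat{\mathrm{OPT}}$ be the optimal utility for the values $\hat V$.

**The rounded instance loses little beyond $\Upsilon$.** Take a mechanism for $V$ with utility at least $(1-\varepsilon)\mathrm{OPT}$. Give the rounded type $\hat v$ the reference option
$$\bigl(\mathbb E[x\mathbf 1_{A}\mid\hat V=\hat v],\ \mathbb E[p\mathbf 1_{A}\mid\hat V=\hat v]\bigr).$$
These allocations are implementable. The reference option is worth at least $\mathbb E[u\mathbf 1_A\mid\hat v]$ to type $\hat v$. Every option is worth at most
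$$u(\hat v)\le\mathbb E[(u(V)+e)\mathbf 1_A+H\mathbf 1_{A^c}\mid\hat v].$$
So the total regret is $O(\varepsilon^2)\mathrm{OPT}$. Also $\sum_i\mathbb E[u_i\mathbf 1_{A_i^c}]\le\Upsilon+\varepsilon^2\,\mathrm{OPT}$ by (17). Lemma 1 with $\tau=\infty$, together with (F3), gives
$$\widehat{\mathrm{OPT}}\ge\mathrm{OPT}-\Upsilon-O(\varepsilon)\mathrm{OPT}.$$

**Returning to the true values.** Run the algorithm on $\hat V$, but compute the surcharges of Section 5.2 for buyers with values $\bar V$. Keep the reference choices determined by $\hat V$. Reference utilities and regrets change by $O(e_i)$. In each tail menu, the option designed for $\hat V_{ij}$ remains optimal for $\bar V_{ij}$, because the prices lie at support points. The menus therefore give these buyers total utility at least $(1-O(\varepsilon))\widehat{\mathrm{OPT}}-O(\varepsilon)\mathrm{OPT}$.

Now add each item to each menu at price $H$, and let buyers choose using their true values. Choices change only on $A_i^c$. By (17), these events have total probability at most $\varepsilon^2/(nm)$, so they can be included in the excess probability of Section 5.2.

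On $A_i^c$, the utility previously counted was at most $2H$, and the buyer now gets at least $\max_j(V_{ij}-H)^+$. By independence and (17), total utility increases by at least $(1-\varepsilon)\Upsilon-2\varepsilon^2\,\mathrm{OPT}$. The rest of Section 5.2 applies with $\mu'$ sampled from the true values. The resulting mechanism has utility $(1-O(\varepsilon))\mathrm{OPT}$, which completes the proof of Theorem 3. ∎
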